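# Heat flow and the sharp weak polynomial Freiman–Ruzsa theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kane and Tao showed that subsets of $\{0,1\}^d$ contain polynomially fewer additive patterns than the trivial bound allows. We prove a coordinate-free inverse theorem behind this phenomenon: a set with many patterns has polynomially large intersection with a low-dimensional subspace. The constant in the dimension bound is optimal for additive energy, for Gowers norms and for small doubling. We deduce Shao's conjecture on additive energy in cubes and Tao's conjecture on the entropy of sums. The proofs use an adaptive heat flow, and need neither Freiman's theorem nor the finite-field polynomial Freiman–Ruzsa theorem.

## 1. Introduction

Logarithms are natural unless marked otherwise. For a linear pattern, let $N(A)$ count its occurrences in $A$. Let $t_n$ be the least exponent such that $N(A)\le |A|^{t_n}$ for all $d$ and all $A\subset\{0,\dots,n-1\}^d$. Kane and Tao determined $t_2$ for $y_1+y_2=y_3$ and for the additive energy $E(A)$.

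Such a cube meets each $r$-dimensional affine subspace in at most $n^r$ points, so its large subsets are necessarily high-dimensional. The underlying question is how much additive structure each dimension costs.

### Previous results

These are the best results known to me. I have not been able to search the literature.

* **Cubes.** De Dios Pont,  Greenfeld, Ivanisvili and Madrid (2023) and Kovač (2023) treated higher energies for $n=2$, and the former raised the problem for larger $n$. Shao (*Additive energies of subsets of discrete cubes*, 2024) proved for additive energy that
$$3-(1+o(1))\frac{\log(3\sqrt3/4)}{\log n}\le t_n\le 3-\frac{c}{\log n}$$
for some $c>0$, and conjectured that the lower bound is correct. Beker, Crmarić and Kovač (2024) obtained bounds with the same gap for Gowers norms.
* **Dimension.** If $|A+A|\le K|A|$, then some affine subspace of dimension $O(\log K)$ contains $K^{-O(1)}|A|$ points of $A$. This is the weak polynomial Freiman–Ruzsa theorem of Gowers, Green, Manners and Tao (*On a conjecture of Marton*, Annals, 2025). It extends to large energy by Balog–Szemerédi–Gowers. Its dimension constant is not optimal. The Freiman–Bilu theorem, quantified by Green and Tao (2006), reaches the optimal dimension $\log_2K$, but without polynomial bounds.
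* **Entropy.** Let $S_q$ be a sum of $q$ independent copies of a random variable $X$ in a torsion-free abelian group. Tao (*Sumset and inverse sumset theory for Shannon entropy*, 2010) conjectured that $H(S_{q+1})-H(S_q)\ge\frac12\log\frac{q+1}{q}-o(1)$ as $H(X)\to\infty$. He proved the case $q=1$, and Gavalakis proved the log-concave case on $\mathbb Z$.

### New results

A *system* is a list of nonzero vectors $v_1,\dots,v_k$ spanning $\mathbb R^m$, $m\ge2$, which is *connected*: it cannot be split into two nonempty lists whose spans meet only in $0$. For $x\in(\mathbb R^d)^m$, write $v_j\cdot x=\sum_i v_{ji}x_i\in\mathbb R^d$. Put
$$Q=\sum_jv_jv_j^T,\qquad c_j=v_j^TQ^{-1}v_j,\qquad u_j=c_j^{-1/2}Q^{-1/2}v_j .$$
Then
$$|u_j|=1,\qquad \sum_jc_ju_ju_j^T=\mathrm{Id},\qquad \sum_jc_j=m. \tag{1}$$

Call $B\subset\{1,\dots,k\}$ a *basis* if $u_B=(u_j)_{j\in B}$ is a basis of $\mathbb R^m$. Let $\Theta$ be the set of probability distributions on bases with $\Pr(j\in B)=c_j$ for all $j$. Applying Cauchy–Binet to $\det(\mathrm{Id}+tc_ju_ju_j^T)=1+tc_j$ shows that
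$$\theta^0_B=(\det u_B)^2\prod_{j\in B}c_j$$
is an element of $\Theta$ with full support. Define
$$\kappa=\max_{\theta\in\Theta}\sum_B\theta_B\log\frac1{|\det u_B|}.$$
By connectedness some basis is not orthonormal, so Hadamard's inequality gives $\kappa>0$.

**Theorem 1.** *Fix a system. Let $K\geq1$, and let $\mu_1,\dots,\mu_k$ be finitely supported probability measures on $\mathbb R^d$ with*
$$\sum_{x\in(\mathbb R^d)^m}\prod_j\mu_j(v_j\cdot x)^{c_j}\ge\frac1K .$$
*For every $0<\eta<1$ there is a linear subspace $W$ such that*
$$\dim W\le\frac{\log K}{(1-\eta)\kappa},\qquad \max_y\mu_j(y+W)\ge K^{-C/\eta}\quad\text{for all }j.$$
*The constant $C$ depends only on the system.*

For example, if $E(A)\ge|A|^3/K$, then $K^{-C/\eta}|A|$ points of $A$ lie in an affine subspace of dimension at most
$$\frac{\log K}{(1-\eta)\log(3\sqrt3/4)}.$$

Section 5 computes $\kappa$ for the following patterns. Here $k\ge3$, $q\ge2$, and the $a_j$ are nonzero integers, not all of the same sign.

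| Pattern | $m$ | $e^{2\kappa}$ |
|---|---|---|
| $a_1y_1+\dots+a_ky_k=0$ | $k-1$ | $(k-1)^{k-1}/k^{k-2}$ |
| Gowers cubes $(x+\omega\cdot h)_{\omega\in\{0,1\}^q}$ | $q+1$ | $(q+1)^{q+1}/4^q$ |
| $y_1-z_1=\dots=y_q-z_q$ | $q+1$ | $(q+1)^{q+1}/(4q^q)$ |

**Theorem 2.** *For each pattern in the table,*
$$t_n=m-\frac{\kappa}{\log n}+O\big((\log n)^{-3/2}\big).$$
*In particular, Shao's conjecture holds. For these patterns, $\kappa$ cannot be increased in Theorem 1, even for uniform measures on sets.*

**Theorem 3.** *Let $A\subset\mathbb R^d$ be finite and nonempty, with $|A+A|\le K|A|$, and let $0<\eta<1$. Then $A$ is covered by at most $K^{33/\eta^2}$ translates of a subspace of dimension at most $(1-\eta)^{-1}\log_2K$.*

The cubes $\{1,\dots,n\}^r$, with $n\to\infty$, show that the coefficient of $\log_2K$ cannot be less than $1$.

**Theorem 4.** *For every nonconstant, finitely supported $X$ in a torsion-free abelian group, and every $q\ge1$,*
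$$H(S_{q+1})-H(S_q)\ge\Big(1-\frac6{H(X)}\Big)\cdot\frac12\log\frac{q+1}q .$$

This proves Tao's conjecture, with a relative error uniform in $q$.

I claim optimality of $\kappa$ only for the listed patterns. Nothing here proves the strong, convex-progression form of the polynomial Freiman–Ruzsa conjecture.

### Method and credit

We add Gaussian noise to a random variable, and then shrink the noise only in directions where the variable does not yet look smooth. A matrix inequality shows that this reveals little information. The directions where noise survives form $W$, and there the sharp Euclidean inequalities apply.

The Fisher information calculations descend from Stam and Blachman, and from the heat-flow proofs of Brascamp–Lieb inequalities by Carlen–Lieb–Loss, Bennett–Carbery–Christ–Tao and Carlen–Cordero-Erausquin. The adaptive covariance is in the spirit of Eldan's stochastic localization. The dichotomy between smooth and concentrated directions resembles Hochman's inverse theorem. Penalized entropy minimization is used by Gowers–Green–Manners–Tao. Gaussian lower bounds for $t_n$ are due to Shao and Beker–Crmarić–Kovač.

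## 2. The adaptive heat flow

All discrete random variables have finite support. We write $H$, $h$, $I(\cdot\,;\cdot)$ and $D(\cdot\|\cdot)$ for entropy, differential entropy, mutual information and relative entropy. The symbol $\|\cdot\|$ denotes the $L^2$ norm, and $\preceq$ is the positive semidefinite order.

Let $X$ take values in $\mathbb R^d$, and let $Z$ be an independent standard Gaussian. For $\Sigma\succeq0$, put
$$\Phi_X(\Sigma)=I(X;X+\Sigma^{1/2}Z).$$
This is nonincreasing in $\Sigma$ by data processing. It is therefore continuous along decreasing sequences, because mutual information is weakly lower semicontinuous. We have $\Phi_X(0)=H(X)$, and $\Phi_X(t\Sigma)\to0$ as $t\to\infty$ when $\Sigma\succ0$. If $\Sigma$ has range $W$, then $H(X\bmod W)\le\Phi_X(\Sigma)$.

For $\Sigma\succ0$, let $Y=X+\Sigma^{1/2}Z$ and $\rho=\mathbb E[Z\mid Y]$, and put
$$J_X(\Sigma)=\mathbb E\rho\rho^T=\mathbb E\rho Z^T .$$
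This matrix is continuous in $\Sigma$, and $0\preceq J_X\preceq\mathrm{Id}$. The Fisher information matrix of $Y$ is $\Sigma^{-1/2}J_X\Sigma^{-1/2}$. Since Fisher information decreases under convolution,
$$J_X(s\Sigma)\preceq sJ_X(\Sigma)\qquad(s\ge1). \tag{2}$$

For a $C^1$ function $F$ on positive definite matrices, define
$$\partial F=-2\Sigma^{1/2}(\nabla F)\Sigma^{1/2}.$$
Along a path with $\dot\Sigma=-\Sigma^{1/2}P\Sigma^{1/2}$, we have $\dot F=\frac12\operatorname{tr}(P\,\partial F)$. In particular, if $\partial F\succeq0$ everywhere, then $F(t\Sigma)$ is nonincreasing in $t$. De Bruijn's identity says that $\nabla_\Sigma h(Y)$ is half the Fisher information matrix. In our notation it reads
$$\partial\Phi_X=\mathrm{Id}-J_X. \tag{3}$$

Now take random variables $X_j$ in $\mathbb R^d$ and weights $p_j>0$ with sum $1$. Put
$$\Phi=\sum_jp_j\Phi_{X_j},\qquad J=\sum_jp_jJ_{X_j}.$$

**Lemma 5.** *Suppose there is a $C^1$ function $F$ on positive definite matrices with*
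$$0\le F\le M,\qquad J-J^2\preceq\partial F. \tag{4}$$
*Let $0<\varepsilon<1$. Then there is a decreasing sequence of positive definite matrices $\Sigma_\nu$, whose limit $\Sigma_\infty$ has range $W$ of dimension $r$, such that:*

(a) $\sum_jp_jH(X_j\bmod W)\le M/\varepsilon$;

(b) $w^TJ(\Sigma_\nu)w\le2\varepsilon|w|^2$ *for $w\in W$ and $\nu<\infty$;*

(c) $\Phi(\Sigma_\nu)-\Phi(s\Sigma_\nu)\ge\frac r2\big(\log s-2\varepsilon(s-1)\big)$ *for $s\ge1$ and $\nu\le\infty$.*

*Proof.* Starting from $\Sigma(0)=R\,\mathrm{Id}$, solve
$$\dot\Sigma=-\Sigma^{1/2}P\Sigma^{1/2},\qquad P=(J(\Sigma)-\varepsilon\,\mathrm{Id})_+,$$
where the subscript denotes the positive part of a symmetric matrix. Since $0\preceq P\preceq\mathrm{Id}$, any solution satisfies $Re^{-t}\mathrm{Id}\preceq\Sigma(t)\preceq R\,\mathrm{Id}$. Peano's theorem therefore gives a solution for all $t\geq0$. It decreases to a limit $\Sigma_\infty$, whose range we call $W$.

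The matrix $P$ commutes with $J$ and vanishes on the eigenspaces of $J$ with eigenvalue at most $\varepsilon$. Hence
$$\dot F\ge\tfrac12\operatorname{tr}\big(PJ(\mathrm{Id}-J)\big)\ge\tfrac\varepsilon2\operatorname{tr}\big(P(\mathrm{Id}-J)\big)=\varepsilon\dot\Phi .$$
It follows that
$$\sum_jp_jH(X_j\bmod W)\le\Phi(\Sigma_\infty)\le\Phi(R\,\mathrm{Id})+M/\varepsilon .$$
The left side takes only finitely many values as $W$ varies, and $\Phi(R\,\mathrm{Id})\to0$ as $R\to\infty$. So (a) holds for large $R$. Fix such an $R$.

Let $\Pi$ be the orthogonal projection onto $W$. For some $\lambda>0$ we have $\Sigma(t)\succeq\Sigma_\infty\succeq\lambda\Pi$. Thus
$$\lambda\int_0^\infty\operatorname{tr}(\Pi P)\,dt\le\int_0^\infty\operatorname{tr}(\Sigma P)\,dt\le\operatorname{tr}\Sigma(0)<\infty .$$
Choose times $t_\nu\uparrow\infty$ at which $\operatorname{tr}(\Pi P)\le\varepsilon$, and put $\Sigma_\nu=\Sigma(t_\nu)$. Since $J\preceq\varepsilon\,\mathrm{Id}+P$, we get (b).

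Finally, (2), (3), (b) and $\mathrm{Id}-J\succeq0$ give
$$\Phi(\Sigma_\nu)-\Phi(s\Sigma_\nu)=\frac12\int_1^s\operatorname{tr}\big(\mathrm{Id}-J(t\Sigma_\nu)\big)\frac{dt}t\ge\frac r2\int_1^s(1-2\varepsilon t)\frac{dt}t .$$
This is (c) for finite $\nu$. Letting $\nu\to\infty$ gives the remaining case. ∎

To verify (4), we will fix $\Sigma\succ0$ and $w\in\mathbb R^d$, and write
$$f_j(X_j,Z)=\mathbb E[w\cdot Z\mid X_j+\Sigma^{1/2}Z],\qquad \bar f_j(z)=\mathbb Ef_j(X_j,z).$$
The function $\bar f_j$ has Gaussian mean zero. For $b\in\mathbb R^d$,
$$\sum_jp_j\|f_j-b\cdot Z\|^2=w^TJw-2w^TJb+|b|^2.$$
Minimizing over $b$ and using orthogonality gives
$$w^T(J-J^2)w=\sum_jp_j\|f_j-\bar f_j\|^2+\min_b\sum_jp_j\|\bar f_j(Z)-b\cdot Z\|^2. \tag{5}$$

We also use Mehler's formula. Let $\varphi^{(\ell)}$ be the degree-$\ell$ Hermite component of $\varphi$. If $Z_1,Z_2$ are jointly Gaussian standard vectors with cross-covariance $g\,\mathrm{Id}$, then
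$$\mathbb E[\varphi(Z_1)\mid Z_2]=\sum_\ell g^\ell\varphi^{(\ell)}(Z_2). \tag{6}$$

## 3. Sums of independent copies

**Proposition 6.** *Let $X,X'$ be independent and identically distributed in $\mathbb R^d$, and let $\sigma=H(X+X')-H(X)$. Then (4) holds for the single variable $X$ with $M=4\sigma$. Moreover, for all $\Sigma\succ0$,*
$$\sigma\ge\Phi_X(\Sigma)-\Phi_X(2\Sigma). \tag{7}$$

*Proof.* Define
$$F_1(\Sigma)=\Phi_{X+X'}(\Sigma)-\Phi_X(\Sigma),\qquad F_2(\Sigma)=\Phi_{X+X'}(2\Sigma)-\Phi_X(\Sigma).$$
We bound the two terms of (5) in turn.

Let $g_1=\mathbb E[w\cdot Z\mid X+X'+\Sigma^{1/2}Z]$. Since $f(X,Z)=\mathbb E[w\cdot Z\mid X+\Sigma^{1/2}Z,X']$, the variable $g_1$ is an orthogonal projection of $f(X,Z)$. So (3) gives
$$w^T\partial F_1w=\|f(X,Z)-g_1\|^2 .$$
The same holds with $X'$ in place of $X$, with the same $g_1$. Therefore
$$\|f-\bar f\|^2=\tfrac12\|f(X,Z)-f(X',Z)\|^2\le2w^T\partial F_1w. \tag{8}$$

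Next take another independent standard Gaussian $Z'$. Put $Z_+=(Z+Z')/\sqrt2$ and
$$g_2=\mathbb E[w\cdot Z_+\mid X+X'+(2\Sigma)^{1/2}Z_+].$$
Conditioning first on the two variables $X+\Sigma^{1/2}Z$ and $X'+\Sigma^{1/2}Z'$ gives, in the same way,
$$w^T\partial F_2w=\Big\|\frac{f(X,Z)+f(X',Z')}{\sqrt2}-g_2\Big\|^2.$$
Average over $X,X'$ inside the norm. This does not increase the norm, and it turns $g_2$ into a function of $Z_+$. By (6), the squared distance from $(\bar f(Z)+\bar f(Z'))/\sqrt2$ to the functions of $Z_+$ is $\sum_{\ell\ge1}(1-2^{1-\ell})\|\bar f^{(\ell)}\|^2$. Hence
$$\min_b\|\bar f(Z)-b\cdot Z\|^2=\sum_{\ell\ge2}\|\bar f^{(\ell)}\|^2\le2w^T\partial F_2w. \tag{9}$$

By (5), (8) and (9), we have $J-J^2\preceq\partial(2F_1+2F_2)$. Each $F_i(t\Sigma)$ is nonincreasing in $t$, with limits $\sigma$ at $0$ and $0$ at infinity. So $0\le F_i\le\sigma$, which proves (4). Finally,
$$\Phi_X(\Sigma)-\Phi_X(2\Sigma)=F_1(2\Sigma)-F_2(\Sigma)\le\sigma.\qquad∎$$

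### Proof of Theorem 3

Let $X$ be uniform on $A$, so that $\sigma\le\log K$. Put $\lambda=\eta/2$ and apply Lemma 5 with $\varepsilon=\lambda^2/2$. Then
$$H(X\bmod W)\le32\eta^{-2}\log K.$$
Some coset of $W$ therefore contains a subset $A_0\subset A$ of size at least $K^{-32/\eta^2}|A|$. The set $A+A$ contains disjoint translates of $A_0$, one for each coset meeting $A$. So at most $K^{33/\eta^2}$ cosets meet $A$.

It remains to bound $r=\dim W$. Let $\Sigma=\Sigma_1$ and $Y=X+(\Sigma/\lambda)^{1/2}Z$. Now let $X'$ be a copy of $X$ that is *conditionally* independent of $X$ given $Y$, with the same conditional law. Since $X+X'\in A+A$,
$$\log K\ge\big[H(X+X'\mid Y)-H(X\mid Y)\big]+\big[I(X+X';Y)-I(X;Y)\big]. \tag{10}$$

For the first bracket, apply (7) to the conditional laws of $X$ given $Y$, with covariance $\Sigma/(1-\lambda)$, and average. Two observations with independent Gaussian noises of covariances $\Sigma/a$ and $\Sigma/b$ carry the same information as one with covariance $\Sigma/(a+b)$. By the chain rule and Lemma 5(c), the first bracket is at least
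$$\Phi_X(\Sigma)-\Phi_X\Big(\frac{2\Sigma}{1+\lambda}\Big)\ge\frac r2\Big(\log\frac2{1+\lambda}-\lambda^2\Big).$$

The second bracket equals $h(Y\mid X)-h(Y\mid X+X')$. Define $Z'$ by $Y=X'+(\Sigma/\lambda)^{1/2}Z'$. Then $Z'$ is standard Gaussian, and conditional independence gives
$$\mathbb EZZ'^T=J_X(\Sigma/\lambda)=:J'.$$
Thus $(Z+Z')/2$ has covariance $(\mathrm{Id}+J')/2$. We have $h(Y\mid X+X')\le h\big(Y-\frac{X+X'}2\big)$, and Gaussians maximize entropy for a given covariance. So the second bracket is at least
$$-\frac12\log\det\frac{\mathrm{Id}+J'}2\ge\frac r2\log\frac2{1+\lambda}.$$
Here we used that $J'\preceq\mathrm{Id}$, and that $J'$ has at least $r$ eigenvalues at most $2\varepsilon/\lambda=\lambda$, by (2) and Lemma 5(b).

Substituting in (10) gives
$$\log K\ge r(\log2-\lambda-\lambda^2/2)\ge r(1-\eta)\log2.\qquad∎$$

### Proof of Theorem 4

A finitely generated torsion-free abelian group embeds in $\mathbb R$, so we may take $X$ real. Put $s=(q+1)/q$ and $\delta=H(S_{q+1})-H(S_q)$. We may assume $H(X)>6$ and $\delta<\frac12\log s\le\frac1{2q}$.

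The increments $H(S_{i+1})-H(S_i)=I(X_1;S_{i+1})$ are nonincreasing, by data processing. Hence $H(S_{2q})-H(S_q)<\frac12$. Apply Proposition 6 and Lemma 5 to $S_q$, with $\varepsilon=2/H(X)$. We get
$$H(S_q\bmod W)<H(X)\le H(S_q),$$
so $W=\mathbb R$. Let $\Sigma=\Sigma_1$.

Artstein, Ball, Barthe and Naor (J. Amer. Math. Soc. 17, 2004) proved that $h((Y_1+\dots+Y_q)/\sqrt q)$ is nondecreasing in $q$ for independent, identically distributed, square-integrable real $Y_i$. For $Y_i=X_i+\sqrt{\Sigma/q}\,Z_i$, this says $\Phi_{S_{q+1}}(s\Sigma)\ge\Phi_{S_q}(\Sigma)$. Therefore
$$\begin{aligned}\delta&\ge I(X_{q+1};S_{q+1}+\sqrt{s\Sigma}\,Z)=\Phi_{S_{q+1}}(s\Sigma)-\Phi_{S_q}(s\Sigma)\\&\ge\Phi_{S_q}(\Sigma)-\Phi_{S_q}(s\Sigma)\ge\tfrac12(\log s-2\varepsilon/q).\end{aligned}$$
Since $q\log s\ge\log2>2/3$, we conclude that $\delta\ge\frac12(1-3\varepsilon)\log s$. ∎

## 4. Proof of Theorem 1

In this section $C$ denotes constants depending only on the system. After a linear change of $x$ and a dilation of each $\mu_j$, we may replace $v_j$ by $u_j$.

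For a random variable $X$ in $(\mathbb R^d)^m$, write $X_j=u_j\cdot X$. Define
$$\Delta(X)=\sum_jc_jH(X_j)-H(X),\qquad \Delta_B(X)=\sum_{j\in B}H(X_j)-H(X).$$
For each basis $B$, the variables $(X_j)_{j\in B}$ determine $X$, so $\Delta_B\ge0$. Also $\Delta=\sum_B\theta_B\Delta_B$ for every $\theta\in\Theta$. Using $\theta^0$, we get
$$0\le\Delta_B\le C\Delta. \tag{11}$$

### Step 1. A distribution with a spectral gap

Among all laws on the finite set $\{x:\mu_j(u_j\cdot x)>0\text{ for all }j\}$, choose $X$ minimizing
$$\mathcal E(X)=\Delta(X)+\tfrac14\sum_jc_jD(X_j\|\mu_j).$$
Let $\Lambda\ge1/K$ be the sum in the theorem. If $X^0$ has law $\Lambda^{-1}\prod_j\mu_j(u_j\cdot x)^{c_j}$, direct substitution gives
$$\Delta(X^0)+\sum_jc_jD(X^0_j\|\mu_j)=-\log\Lambda.$$
So the minimizer satisfies
$$\Delta:=\Delta(X)\le\log K,\qquad \sum_jc_jD(X_j\|\mu_j)\le4\log K. \tag{12}$$

The functional $\mathcal E$ equals $\frac34\sum_jc_jH(X_j)-H(X)$ plus a linear function of the law. Multiply the law of $X$ by $1+t\varphi$, where $\mathbb E\varphi(X)=0$. The second derivative of $\mathcal E$ at $t=0$ is nonnegative, which says
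$$\tfrac34\sum_jc_j\|\mathbb E[\varphi\mid X_j]\|^2\le\|\varphi\|^2.$$
Since $\sum_jc_j=m\ge2$, every function $\varphi$ of $X$ satisfies
$$\operatorname{Var}\varphi\le\tfrac32\sum_jc_j\,\mathbb E\operatorname{Var}(\varphi\mid X_j). \tag{13}$$

In the next two steps we verify (4) for the $X_j$, with $p_j=c_j/m$ and $M=C\Delta$.

### Step 2. The first term of (5)

Fix $i\ne j$. By Whitney's characterization of connected matroids, $u_i$ and $u_j$ belong to a common minimal dependent set. Remove $u_j$ from that set and extend the remainder to a basis $\Gamma\cup\{i\}$, where $i\notin\Gamma$. The coefficient $\alpha$ of $u_i$ in the expansion of $u_j$ is nonzero. Hence $\Gamma\cup\{j\}$ is also a basis, and $X_j/\alpha-X_i$ is a function of $X_\Gamma=(X_l)_{l\in\Gamma}$.

Define
$$F_{ij}(\Sigma)=I(X_\Gamma;X_i+\Sigma^{1/2}Z)+I(X_\Gamma;X_j/\alpha+\Sigma^{1/2}Z).$$
By data processing and (11),
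$$0\le F_{ij}\le\Delta_{\Gamma\cup\{i\}}+\Delta_{\Gamma\cup\{j\}}\le C\Delta.$$

Each summand of $F_{ij}$ has the form $\Phi_V-\Phi_{V\mid X_\Gamma}$, where the second term is averaged over the conditional laws. Put
$$g=\mathbb E[w\cdot Z\mid X_\Gamma,\,X_i+\Sigma^{1/2}Z]=\mathbb E[w\cdot Z\mid X_\Gamma,\,X_j/\alpha+\Sigma^{1/2}Z].$$
By (3) and orthogonality,
$$w^T\partial F_{ij}w=\|g-f_i(X_i,Z)\|^2+\big\|g-\mathbb E[w\cdot Z\mid X_j/\alpha+\Sigma^{1/2}Z]\big\|^2 .$$
So $f_i(X_i,Z)$ is within squared distance $2w^T\partial F_{ij}w$ of a function of $(X_j,Z)$. Apply (13) to $\varphi=f_i(X_i,z)$ for each $z$, and integrate against the Gaussian measure. This gives
$$\|f_i-\bar f_i\|^2\le3\sum_{j\ne i}c_j\,w^T\partial F_{ij}w. \tag{14}$$

### Step 3. The second term of (5)

Define
$$F_0(\Sigma)=\sum_jc_j\Phi_{X_j}(\Sigma)-\Phi_X(\mathrm{Id}_m\otimes\Sigma).$$
Let $\mathbf Z=(Z^{1},\dots,Z^{m})$ be standard Gaussian in $(\mathbb R^d)^m$, independent of $X$, and put $Z_j=u_j\cdot\mathbf Z$. Define a random vector $\xi\in\mathbb R^m$ by
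$$\xi_l=\mathbb E\big[w\cdot Z^{l}\mid X+(\mathrm{Id}_m\otimes\Sigma^{1/2})\mathbf Z\big].$$
Then $f_j(X_j,Z_j)=\mathbb E[u_j\cdot\xi\mid X_j+\Sigma^{1/2}Z_j]$. By (1) and (3),
$$w^T\partial F_0w=\mathbb E|\xi|^2-\sum_jc_j\|f_j\|^2=\sum_jc_j\|u_j\cdot\xi-f_j(X_j,Z_j)\|^2. \tag{15}$$
In particular $\partial F_0\succeq0$. Taking limits along rays gives
$$0\le F_0\le\Delta. \tag{16}$$

Average over $X$ inside the norms in (15). By (1), for real numbers $a_j$,
$$\min_{\zeta\in\mathbb R^m}\sum_jc_j(u_j\cdot\zeta-a_j)^2=\sum_jc_ja_j^2-\Big|\sum_jc_ja_ju_j\Big|^2 .$$
Consequently
$$w^T\partial F_0w\ge\sum_jc_j\|\bar f_j\|^2-\mathbb E\Big|\sum_jc_j\bar f_j(Z_j)u_j\Big|^2.$$
Let $g_{ij}=u_i\cdot u_j$, so that $\sum_jc_jg_{ij}^2=1$. By (6), the right side equals
$$\frac12\sum_{\ell\ge1}\sum_{i,j}c_ic_jg_{ij}^2\Big(\|\bar f_i^{(\ell)}\|^2+\|\bar f_j^{(\ell)}\|^2-2g_{ij}^{\ell-1}\langle\bar f_i^{(\ell)},\bar f_j^{(\ell)}\rangle\Big).$$
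This is at least
$$\frac12\sum_{i,j}c_ic_jg_{ij}^2\|\bar f_i^{(1)}-\bar f_j^{(1)}\|^2+\sum_{i,j}c_ic_jg_{ij}^2(1-|g_{ij}|)\sum_{\ell\ge2}\|\bar f_i^{(\ell)}\|^2 .$$

Because the system is connected, so is the graph whose edges are the pairs with $g_{ij}\ne0$. Also, each $i$ has some $j$ with $0<|g_{ij}|<1$. Otherwise every vector would be parallel or orthogonal to $u_i$, which would disconnect the system since $m\geq2$.

Choose $b$ with $\bar f_1^{(1)}(z)=b\cdot z$. These two observations give
$$\sum_j\|\bar f_j(Z)-b\cdot Z\|^2\le C\,w^T\partial F_0w. \tag{17}$$
By (5), (14) and (17), condition (4) holds with $F=C(F_0+\sum_{i\ne j}F_{ij})$ and $M=C\Delta$.

### Step 4. The mass bound

For each basis put $G_B=(\sum_{j\in B}u_ju_j^T)^{-1}$. Fix $s\ge1$, depending only on the system, with $G_B\preceq s\,\mathrm{Id}$ for all $B$. Apply Lemma 5 with
$$\varepsilon=\eta\min\Big(\frac12,\frac\kappa{ms}\Big).$$
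By data processing, Lemma 5(a) and (12),
$$\mathbb E\log\frac1{\mu_j(X_j+W)}\le H(X_j\bmod W)+D(X_j\|\mu_j)\le\frac C\eta\log K .$$
So some coset of $W$ has $\mu_j$-mass at least $K^{-C/\eta}$.

### Step 5. The dimension bound

We may assume $r=\dim W>0$. Let $\Sigma=\Sigma_\infty$. For a positive definite $m\times m$ matrix $G$, let $N_G$ be an independent centered Gaussian with covariance $G\otimes\Sigma$. It is nondegenerate on $W^m$. Put $\Psi(G)=I(X;X+N_G)$.

For $j\in B$, the vector $u_j\cdot N_{G_B}$ has covariance $\Sigma$. Subadditivity gives
$$H(X\mid X+N_{G_B})\le\sum_{j\in B}H(X_j\mid X_j+u_j\cdot N_{G_B}).$$
Equivalently,
$$\Delta_B\ge\sum_{j\in B}\Phi_{X_j}(\Sigma)-\Psi(G_B). \tag{18}$$

Write $\bar X=X\bmod W^m$. Computing differential entropies on cosets of $W^m$, we have
$$\Psi(G)=H(\bar X)+h(X+N_G\mid\bar X)-h(N_G).$$
The middle term is nondecreasing in $G$. Also $h(N_G)$ equals $\frac r2\log\det G$ plus a term independent of $G$. Since $\det G_B=(\det u_B)^{-2}$, it follows that
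$$\Psi(G_B)\le\Psi(s\,\mathrm{Id})+\frac{rm}2\log s+r\log|\det u_B|. \tag{19}$$
Applying (16) at $s\Sigma_\nu$ and letting $\nu\to\infty$ gives
$$\Psi(s\,\mathrm{Id})\le\sum_jc_j\Phi_{X_j}(s\Sigma). \tag{20}$$

Combine (18)–(20), and average with the $\theta\in\Theta$ that attains $\kappa$. By Lemma 5(c),
$$\Delta\ge m\big(\Phi(\Sigma)-\Phi(s\Sigma)\big)-\frac{rm}2\log s+r\kappa\ge r(\kappa-ms\varepsilon)\ge r(1-\eta)\kappa .$$
Since $\Delta\le\log K$, Theorem 1 follows. ∎

## 5. Proof of Theorem 2

### The constants

Use the following integer systems for the three rows of the table.

1. Take $e_1,\dots,e_{k-1},-\sum_ie_i$. Here $\det Q=k$.
2. Take $(1,\omega)$ for $\omega\in\{0,1\}^q$. Here $\det Q=2^{q(q+1)}4^{-q}$.
3. Take $e_i$ and $e_i+e_0$ for $1\le i\le q$. Here $\det Q=q2^{q-1}$.

With $a_j=1$ in the last two cases,
$$N(A)=\#\{x:v_j\cdot x\in a_jA\text{ for all }j\},$$
where $a_jA$ denotes the dilate.

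The first system is a single minimal dependent set. The other two are connected through their overlapping four-term relations. Each system has a basis of determinant $\pm1$, and a group of linear maps permuting its vectors transitively. These maps preserve $Q$, so they have determinant $\pm1$, and all $c_j$ equal $m/k$.

Averaging that basis over the group gives a $\theta\in\Theta$ supported on bases with $|\det v_B|=1$. This $\theta$ attains $\kappa$, because every basis has $|\det v_B|\ge1$. Thus
$$\kappa=\tfrac12\log\big((m/k)^m\det Q\big), \tag{21}$$
which gives the table.

### The upper bound

Let $A\subset\{0,\dots,n-1\}^d$ have $N(A)=|A|^m/K>0$. Apply Theorem 1 with $\mu_j$ uniform on $a_jA$. An $r$-dimensional affine subspace projects injectively onto some $r$ coordinates, so it contains at most $n^r$ points of $A$. Therefore
$$\log|A|\le\Big(\frac{\log n}{(1-\eta)\kappa}+\frac C\eta\Big)\log K. \tag{22}$$
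Taking $\eta=(\log n)^{-1/2}$ gives $t_n\le m-\kappa/\log n+O((\log n)^{-3/2})$.

### The lower bound

Choose $x^*\in\mathbb R^m$ with $0<(v_j\cdot x^*)/a_j<1$ for all $j$. In the first row this is possible because the $a_j$ have both signs. Put $a=\prod_j|a_j|$ and $T=n/\log^2n$.

Let $V$ be a centered Gaussian with covariance $Q^{-1}$, conditioned on $V^TQV\le\log^2n$. Rounding coordinatewise, put
$$X=a\lfloor nx^*/a+TV\rfloor .$$
For large $n$, each $Y_j=(v_j\cdot X)/a_j$ takes values in $\{0,\dots,n-1\}$.

A density on a unit cube has nonpositive entropy, so $H(X)\ge h(TV)$. The Gaussian tail bound then gives
$$H(X)\ge\tfrac m2\log(2\pi eT^2)-\tfrac12\log\det Q-O(1/n).$$

The integer variable $v_j\cdot X/a$ has standard deviation at most $T\sqrt{m/k}+O(1)$. Any integer variable $U$ satisfies $H(U)\le\frac12\log(2\pi e(\operatorname{Var}U+\frac1{12}))$, as one sees by adding uniform noise. So all $H(Y_j)$ are bounded by a quantity
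$$H^*=\tfrac12\log(2\pi eT^2m/k)+O(1/T)=\log n-O(\log\log n).$$
By (21), $H(X)\ge mH^*-\kappa-O(1/T)$.

Take $d$ independent copies of $X$ and let $d\to\infty$. By the law of large numbers, there is a typical set of $e^{d(H(X)-o(1))}$ sequences whose image under each map $x\mapsto(v_j\cdot x)/a_j$ has size at most $e^{d(H^*+o(1))}$. Let $A\subset\{0,\dots,n-1\}^d$ be the union of these $k$ images. Every sequence in the typical set contributes to $N(A)$, so
$$t_n\ge\frac{H(X)}{H^*}\ge m-\frac\kappa{\log n}-O\Big(\frac{\log\log n}{\log^2n}\Big).$$

Finally, if Theorem 1 held for uniform measures with some $\kappa'>\kappa$, then (22) would hold with $\kappa'$. For small fixed $\eta$ and large $n$, this contradicts the lower bound just proved. ∎
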